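\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\cN{\mathscr{N}}
\def\cV{\mathscr{V}}
\def\cW{\mathscr{W}}
\def\bA{\mathbf{A}}
\def\rd{\,\mathrm{d}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Newtonian repulsion of $N$ particles]{Newtonian repulsion of $N$ particles: the Morse index controls the distance to steady state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $N$ particles in $\R^d$, $d\ge2$, which repel each other through the Newtonian potential and are held together by confinement or attraction. Even when the mean-field equation has a unique steady state, the particle system has equilibria far away from it. We prove that the Morse index is the only obstruction. Apart from $O(k)$ outlying particles, an equilibrium with $k$ unstable directions matches the steady state down to the length $((k+1)/N)^{1/d}$, in the $\infty$-Wasserstein sense and up to the free boundary. In particular, every local minimizer is separated and lies at the optimal distance $N^{-1/d}$. For analytic potentials, almost every trajectory ends up that close, and the initial data which end up at a macroscopic distance have codimension proportional to $N$. The results cover radial confinement, anisotropic harmonic traps and near-quadratic attraction. The main new tool is a quantitative form of Earnshaw's theorem.
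\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the equilibria and the large time behavior of the first-order particle system
\begin{equation}\label{ode}
\dot x_i=-\frac1N\sum_{j\ne i}\nabla(\cN+\cW)(x_i-x_j)-\nabla\cV(x_i),\qquad i=1,\dots,N,
\end{equation}
for $N\ge2$ distinct points $X=(x_1,\dots,x_N)$ of $\R^d$, $d\ge2$. Here $\cV$ is a confining potential, $\cW$ is an even attraction potential, and $\cN$ is the Newtonian potential,
\[
\cN(x)=-\frac1{2\pi}\log|x|\quad(d=2),\qquad \cN(x)=\frac{|x|^{2-d}}{(d-2)|\mathbb S^{d-1}|}\quad(d\ge3).
\]
The system is a basic model of swarming \cite{FHK11}, and its equilibria describe charges in a trap \cite{DO99}. For suitable data and bounded times, the empirical measure $\mu_X=\frac1N\sum_i\delta_{x_i}$ is governed, as $N\to\infty$, by the aggregation equation \cite{Ser20}
\begin{equation}\label{pde}
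\partial_t\rho=\nabla\cdot(\rho\nabla\Phi),\qquad \Phi=(\cN+\cW)*\rho+\cV.
\end{equation}
By a \emph{steady state} we mean a bounded, compactly supported probability density $\rho$ such that $\nabla\Phi=0$ on $\supp\rho$. Shu and Tadmor \cite{ST21}, extending the quadratic case \cite{BLL12}, proved that a radial confinement with $0<a\le\Delta\cV\le A$ has a unique steady state $\rho_\infty$, and that it attracts a large class of solutions of \eqref{pde}. They also proved uniqueness for near-quadratic attraction.

These results take the limit $N\to\infty$ first. An actual swarm has $N$ fixed while $t\to\infty$. It descends along the gradient of
\[
E_N(X)=\frac1{2N^2}\sum_{i\ne j}(\cN+\cW)(x_i-x_j)+\frac1N\sum_i\cV(x_i)
\]
towards an \emph{equilibrium}, that is, a critical point of $E_N$. Here uniqueness fails badly. Under radial confinement there is, for every $N$, an equilibrium with all particles on one line (see the Appendix). Moreover, the dynamics has no reason to select a global minimizer, and those are the equilibria for which a quantitative theory exists.

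The \emph{index} $k=k(X)$ of an equilibrium is the number of negative eigenvalues of $D^2E_N(X)$, counted with multiplicity. We call $X$ \emph{stable} if $k=0$; every local minimizer is stable. We ask which equilibria are described by $\rho_\infty$, down to what length scale, and whether the particles find them. The index answers all three questions.

\section{Main results}

The positive constants $C,c$ may change from line to line. They depend on $d$ and on the potentials, never on $N$ or $X$. We write $B(z,r)$ for open balls, $B_r=B(0,r)$, and
\[
r_i:=\min_{j\ne i}|x_i-x_j|.
\]
The distance $W_\infty(\mu,\nu)$ is the least $r$ such that some coupling of $\mu$ and $\nu$ is supported in $\{|x-y|\le r\}$.

\subsection{Newtonian repulsion with confinement}
In this subsection $\cW=0$.

\medskip\noindent
{\bf Close particles create unstable directions}. Earnshaw's theorem says that electrostatic forces alone cannot hold a charge in strictly stable equilibrium, because $D^2\cN$ is traceless. Our first result counts the unstable directions. It holds for all configurations, in equilibrium or not.

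\begin{theorem}\label{thm_E}
There are $c_d\in(0,1]$ and $C_d$, depending only on $d$, with the following property. Let $\bA$ be the Hessian of $\sum_{i<j}\cN(x_i-x_j)$ at a configuration of distinct points. Then for every $\lambda>0$,
\[
\#\{i:\ r_i<c_d\lambda^{-1/d}\}\le C_d\,\#\{\text{eigenvalues of $\bA$ below $-\lambda$}\}.
\]
\end{theorem}

The proof is given in section \ref{sec_E}. For continuum energies, local minimality is known to prevent concentration \cite{BCLR13,CDM16}. Deriving a priori bounds from the Morse index is an idea from elliptic equations \cite{BL92}.

\medskip\noindent
{\bf Regular confinements}. We say that $\cV$ is \emph{regular} if
\begin{itemize}
\item[(V1)] $\cV\in C^3$, $D^2\cV$ is bounded, and $x\cdot\nabla\cV(x)\ge c|x|^2-C$;
\item[(V2)] equation \eqref{pde} has exactly one steady state $\rho_\infty$;
\item[(V3)] $\Sigma:=\supp\rho_\infty$ is the closure of a connected open set with $C^2$ boundary, $\Delta\cV>0$ on $\Sigma$, and $\Phi_\infty:=\cN*\rho_\infty+\cV$ has no critical point outside $\Sigma$.
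\end{itemize}
These conditions involve only the continuum problem. They hold in the following two cases.

\begin{lemma}\label{lem_reg}
Every radial $\cV\in C^3$ with $0<a\le\Delta\cV\le A$ is regular. So is every positive definite quadratic form.
\end{lemma}

\begin{proof}
In the radial case $\cV'(r)/r\in[a/d,A/d]$ and $\cV''=\Delta\cV-(d-1)\cV'/r$, which gives (V1). For the rest we use the comparison argument of \cite[Theorem 2.2 and Remark 2.2]{ST21}. In both cases there is a smooth convex body $K$, centered at $0$, such that $\cN*(\Delta\cV\chi_{tK})+\cV$ is constant on $tK$ for all $t>0$. In the radial case $K$ is a ball. In the quadratic case it is an ellipsoid, by the classical fact that every positive definite form with unit Laplacian equals $\mathrm{const}-\cN*\chi_K$ inside some ellipsoid $K$; see \cite{DF86}.

Let $\rho$ be a steady state. Since $D^2\Phi=0$ a.e.\ on $\{\nabla\Phi=0\}$, we have $\rho\le\Delta\cV$. If $\supp\rho\subset tK$ and $n$ is the outer normal at $x\in\partial(tK)$, then
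\[
n\cdot\nabla\Phi(x)=\frac1{|\mathbb S^{d-1}|}\int_{tK}\frac{n\cdot(x-y)}{|x-y|^d}\,(\Delta\cV-\rho)(y)\rd y .
\]
This is positive unless $\rho=\Delta\cV\chi_{tK}$. The smallest admissible $t$ gives (V2), since the mass determines $t$. The larger values of $t$ give (V3).
\end{proof}

\noindent
{\bf Distance of an equilibrium to the steady state}. Here is our main result.

\begin{theorem}\label{thm_V}
Let $\cV$ be regular and let $X$ be any equilibrium of \eqref{ode}, of index $k$. Set
\[
h:=\Big(\frac{k+1}N\Big)^{1/d},
\]
and let $\hat x_i$ be a point of $\Sigma$ nearest to $x_i$. Then
\begin{equation}\label{main1}
W_\infty\Big(\frac1N\sum_i\delta_{\hat x_i},\,\rho_\infty\Big)\le Ch,
\end{equation}
and all but at most $Ck$ of the particles satisfy
\begin{equation}\label{main2}
|x_i-\hat x_i|\le Ch,\qquad r_i\ge cN^{-1/d}.
\end{equation}
If $d=2$ and $\cV$ is radial as in Lemma \ref{lem_reg}, then also $W_\infty(\mu_X,\rho_\infty)\le Ch$.
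\end{theorem}

The length $h$ is the size of a region normally occupied by $k+1$ particles. Above this scale the equilibrium is equidistributed everywhere: since $k/N\le h^d$, the theorem implies
\begin{equation}\label{disc}
|(\mu_X-\rho_\infty)(B(z,r))|\le Ch\,r^{d-1},\qquad z\in\R^d,\ r\ge h.
\end{equation}
It also gives $\|\mu_X-\rho_\infty\|_{BL}\le Ch$ in the dual bounded-Lipschitz norm. Thus equilibria of index $o(N)$ converge to $\rho_\infty$. For $k=0$ we obtain the following.

\begin{corollary}\label{cor}
If $\cV$ is regular, then every stable equilibrium satisfies
\[
\min_i r_i\ge cN^{-1/d},\qquad W_\infty(\mu_X,\rho_\infty)\le CN^{-1/d},\qquad E_N(X)\le\min E_N+CN^{-2/d}.
\]
\end{corollary}

Earlier estimates of this kind concern global minimizers. For those, separation and equidistribution at microscopic scales were proved in \cite{AOC12,RNS15} in the plane, and in \cite{PRN18,AS21} in higher dimensions. Discrepancy bounds of perimeter order are known in the bulk. At the edge of a planar droplet, Marceca and Romero \cite{MR} obtained the perimeter bound up to a factor $\sqrt{\log L}\log\log L$, for windows of $L$ interparticle distances. These works allow more general potentials, and \cite{AS21,MR} also treat positive temperature. They rely on comparison with distant configurations, which is not available at a local minimizer or a saddle. For general critical points in the plane one knows that weak limits satisfy a stationarity identity, which also admits measures carried by curves; see \cite{SS03,MFR11} for closely related models. We know of no earlier estimate in terms of the index.

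Theorem \ref{thm_V} is proved in section \ref{sec_V}, except for its last assertion, which is proved in the Appendix. Theorem \ref{thm_E} allows us to discard $O(k)$ particles and smear the others into a bounded density. Let $M$ be the largest deviation of its electric field from that of $\rho_\infty$. Force balance shows that the corresponding difference of potentials grows sublinearly beyond the length $M$. If $M\gg h$, a blow-up at that length produces an entire steady state, which we exclude by a Liouville theorem.

\begin{remark}
No $N$ points are closer than $cN^{-1/d}$ to $\rho_\infty$, so \eqref{main1} is optimal for bounded $k$. The collinear equilibria of the Appendix show that it is also attained for $k$ of order $N$, and that the outliers cannot be omitted when $d\ge3$. We do not know whether \eqref{main1} is optimal for intermediate $k$.
\end{remark}

\begin{remark}
Under {\rm(V1)} alone, {\rm STEP 1} in the proof of Proposition \ref{prop_M} shows that any sequence of equilibria with $N\to\infty$ and $k=o(N)$ has a subsequence converging weakly to a steady state.
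\end{remark}

\noindent
{\bf Large time behavior}. An equilibrium of large index has a thin basin of attraction. This turns Theorem \ref{thm_V} into a statement about \eqref{ode} which requires no preparation of the data.

\begin{theorem}\label{thm_dyn}
Let $\cV$ be regular and real analytic. Every solution of \eqref{ode} converges to an equilibrium $X_\infty$. For almost every initial configuration,
\[
\lim_{t\to\infty}W_\infty(\mu_{X(t)},\rho_\infty)\le CN^{-1/d}.
\]
For $\theta\ge CN^{-1/d}$, the initial configurations with $\|\mu_{X_\infty}-\rho_\infty\|_{BL}\ge\theta$ form a set of Hausdorff dimension at most $(d-c\theta^d)N$.
\end{theorem}

\begin{proof}
By (V1), the sublevel sets of $E_N$ are compact and free of collisions. Solutions are therefore global, and they converge by \L ojasiewicz's theorem on analytic gradient flows \cite{Loj84}.

We now use the standard argument for avoiding saddles, as in \cite{PP17}. Fix an integer $m\ge1$. By the center-stable manifold theorem \cite[Theorem III.7]{Shub87}, an equilibrium of index at least $m$ has a neighborhood $U$ such that the points whose forward orbit stays in $U$ lie on a Lipschitz graph of dimension at most $dN-m$. Countably many such neighborhoods cover all these equilibria. If $k(X_\infty)\ge m$, the solution lies on one of the graphs at some integer time. The flow maps are diffeomorphisms onto their images, so these initial data have dimension at most $dN-m$.

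The choice $m=1$ and Corollary \ref{cor} give the first claim. For the second, $\theta\le Ch$ and $\theta\ge CN^{-1/d}$ force $k(X_\infty)\ge c\theta^dN$.
\end{proof}

\subsection{Newtonian repulsion with attraction}
Now let $\cV=0$ and
\begin{equation}\label{W}
\cW(x)=\frac{|x|^2}{2d}+w(x),\qquad w\in C^3\ \text{radial},\qquad |\Delta w|\le\eta .
\end{equation}
By \cite[Theorem 2.4]{ST21}, if $\eta$ is small depending on $d$, then \eqref{pde} has a unique steady state $\rho_\infty$ up to translation, and it is radial.

\begin{theorem}\label{thm_W}
There is $\eta=\eta(d)>0$ such that, under \eqref{W}, every equilibrium of index $k$ has a translate which satisfies \eqref{main1}, and satisfies \eqref{main2} for all but $Ck$ particles. If $w$ is real analytic, the conclusions of Theorem \ref{thm_dyn} hold with the distances taken modulo translations.
\end{theorem}

The proof is given in section \ref{sec_W}.

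\section{Unstable directions of Newtonian repulsion}\label{sec_E}

In this section we prove Theorem \ref{thm_E}; all constants depend only on $d$. We begin with two packing estimates.

\begin{lemma}\label{lem_pack}
{\rm(a)} For $p\in\{1,d\}$ and every $j$, $\ \sum_{i\ne j}r_i^d|x_i-x_j|^{-d-p}\le Cr_j^{-p}$.

{\rm(b)} For $z\in\R^d$ and $t>0$, at most $C$ indices $j$ satisfy $r_j\ge t/6$ and $|x_j-z|\le r_j+t$.
\end{lemma}

\begin{proof}
The balls $B(x_i,r_i/2)$ are disjoint. For $i\neq j$ and $y$ in the $i$-th ball, $|y-x_j|/|x_i-x_j|\in[\frac12,\frac32]$. So the sum in (a) is at most $C\int_{|y|\ge r_j/2}|y|^{-d-p}\rd y$.

In (b) take $z=0$. The points with $|x_j|<4t$ are $t/6$-separated, so there are at most $C$ of them. For two of the others, with $|x_j|\ge|x_l|\ge4t$ and directions $\omega_j,\omega_l\in\mathbb S^{d-1}$,
\[
|x_j|-t\le r_j\le|x_j-x_l|\le|x_j|-|x_l|+|x_l|\,|\omega_j-\omega_l| .
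\]
Hence $|\omega_j-\omega_l|\ge3/4$, and there are at most $C$ such directions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_E}]
Identify $\R^{dN}$ with $\R^N\otimes\R^d$, with standard bases $(\mathbf e_i)$ and $(e_\alpha)$. The $d\times d$ blocks of $\bA$ are $\bA_{ij}=-D^2\cN(x_i-x_j)$ for $i\ne j$, and $\bA_{ii}=-\sum_{j\ne i}\bA_{ij}$. All of them are traceless, and in operator norm
\begin{equation}\label{offdiag}
|\bA_{ij}|=\gamma|x_i-x_j|^{-d}\quad(i\ne j),\qquad \gamma=\frac{d-1}{|\mathbb S^{d-1}|}.
\end{equation}
Let $S$ be the span of the eigenvectors with eigenvalue below $-\lambda$, and put $k=\dim S$ and $r=c_d\lambda^{-1/d}$.

\smallskip
{\bf STEP 1} --- $\bA$ is bounded up to an error of rank $Ck$. The space
\[
L=\{\phi\in\R^N:\ \phi\otimes e_\alpha\perp S\ \text{ for all }\alpha\}
\]
has codimension at most $dk$. The form $Q(v)=\langle v,\bA v\rangle+\lambda|v|^2$ is nonnegative on $L\otimes\R^d$. Since the blocks are traceless, $\sum_\alpha Q(\phi\otimes e_\alpha)=d\lambda|\phi|^2$. Thus for $v=\sum_\alpha\phi^\alpha\otimes e_\alpha$ with $\phi^\alpha\in L$,
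\[
0\le Q(v)\le d\sum_\alpha Q(\phi^\alpha\otimes e_\alpha)\le d^2\lambda|v|^2 .
\]
Let $\Pi$ be the orthogonal projection onto $L\otimes\R^d$ and $\bA^0=\Pi\bA\Pi$. We have shown
\begin{equation}\label{split}
\|\bA^0\|\le d^2\lambda,\qquad \rank(\bA-\bA^0)\le2d^2k.
\end{equation}

{\bf STEP 2} --- A rank criterion. Suppose that $I$ is a set of indices and that $\psi_i,\phi_i\in\R^{dN}$, $i\in I$, are vectors with the $\psi_i$ mutually orthogonal. Put $P_{ij}=\langle\psi_i,\bA\phi_j\rangle$, and suppose
\begin{equation}\label{crit}
|\psi_i||\phi_j|\le Cr^d,\qquad P_{ii}\ge c,\qquad \sum_{i,j\in I}P_{ij}^2\le C|I|.
\end{equation}
We claim that $|I|\le Ck$ if $c_d$ is small. Split $P=P^0+P^1$ according to \eqref{split}. By Bessel's inequality, the Hilbert--Schmidt norm satisfies $\|P^0\|_{HS}\le C\lambda r^d|I|^{1/2}$, so $|\tr P^0|\le C\lambda r^d|I|$. Since $\lambda r^d=c_d^d$ is small,
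\[
\tfrac c2|I|\le\tr P^1\le(\rank P^1)^{1/2}\|P^1\|_{HS}\le C(k|I|)^{1/2},
\]
which proves the claim. This use of the trace to bound a rank is standard, see \cite{Alo09}.

We apply the criterion to each of the sets
\[
I_1=\{i:\ r_i<r,\ |\bA_{ii}|\ge\tfrac\gamma2r_i^{-d}\},\qquad I_2=\{i:\ r_i<r,\ |\bA_{ii}|<\tfrac\gamma2r_i^{-d}\}.
\]

{\bf STEP 3} --- Large diagonal blocks. For $i\in I_1$ choose unit vectors $a_i,b_i\in\R^d$ with $a_i\cdot\bA_{ii}b_i=|\bA_{ii}|$, and set
\[
\psi_i=|\bA_{ii}|^{-1/2}\mathbf e_i\otimes a_i,\qquad \phi_i=|\bA_{ii}|^{-1/2}\mathbf e_i\otimes b_i .
\]
Then $P_{ii}=1$, and $P_{ij}^2\le Cr_i^dr_j^d|x_i-x_j|^{-2d}$ for $i\ne j$. So \eqref{crit} follows from Lemma \ref{lem_pack}(a) with $p=d$.

\smallskip
{\bf STEP 4} --- Small diagonal blocks. For $i\in I_2$ let $x_{i'}$ be a nearest neighbor of $x_i$. By \eqref{offdiag} there are unit vectors with $a_i\cdot(\bA_{ii'}-\bA_{ii})b_i\ge\frac\gamma2r_i^{-d}$. Since $r_{i'}$ may be much smaller than $r_i$, we now use unequal weights:
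\[
\psi_i=r_i^d\,\mathbf e_i\otimes a_i,\qquad \phi_j=(\mathbf e_{j'}-\mathbf e_j)\otimes b_j,\qquad P_{ij}=r_i^d\,a_i\cdot(\bA_{ij'}-\bA_{ij})b_j .
\]
The first two conditions in \eqref{crit} are clear. For $i\in I_2$ and every $l$, including $l=i$,
\begin{equation}\label{row}
|\bA_{il}|\le\gamma\max\{r_i,|x_i-x_l|\}^{-d}.
\end{equation}
Hence $|P_{ij}|\le2\gamma$, and it suffices to prove $\sum_{i\ne j}|P_{ij}|\le C|I_2|$.

Set $t_{ij}=\max\{r_i,|x_i-x_{j'}|\}$. We use the mean value theorem when $|x_i-x_j|\ge2r_j$, and \eqref{row} otherwise. This gives, for $i\ne j$,
\[
|P_{ij}|\le\frac{Cr_jr_i^d}{|x_i-x_j|^{d+1}}+\gamma\Big(\frac{r_i}{t_{ij}}\Big)^d\chi_{\{|x_i-x_j|<2r_j\}} .
\]
For fixed $j$, the first term has a bounded sum over $i$, by Lemma \ref{lem_pack}(a) with $p=1$.

We sum the second term over $j$ with $i$ fixed. When it is nonzero, $t_{ij}\le3r_j$. So if $t/2<t_{ij}\le t$, then $r_j\ge t/6$ and $|x_j-x_i|\le r_j+t$. By Lemma \ref{lem_pack}(b) this happens for at most $C$ indices $j$. Taking $t=2^mr_i$, $m\ge0$, we bound the sum by $C\sum_m2^{-md}\le C$.

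Thus \eqref{crit} holds for $I_2$ as well, and $|I_1|+|I_2|\le Ck$.
\end{proof}

\section{Equilibria of Newtonian repulsion with confining potential}\label{sec_V}

In this section we prove Theorem \ref{thm_V} and Corollary \ref{cor}. Write $f=\Delta\cV$, so that $\rho_\infty=f\chi_\Sigma$. Let $\zeta$ be $\Phi_\infty$ minus its constant value on $\Sigma$. We denote by $[u]_K$ the $C^{1/2}$ H\"older seminorm of $u$ on a set $K$.

Outside $\Sigma$, the field $\nabla\zeta$ solves $\Delta\nabla\zeta=\nabla f$ with zero boundary values, so it is $C^1$ up to $\partial\Sigma$. Its tangential derivatives vanish there, so $D^2\zeta=f\,n\otimes n$ on the outer side of $\partial\Sigma$. Thus $\nabla\zeta$ is locally Lipschitz and
\begin{equation}\label{edge}
\nabla\zeta(x)=f(\hat x)(x-\hat x)+o(|x-\hat x|)\qquad\text{uniformly as }\dist(x,\Sigma)\to0,
\end{equation}
where $\hat x$ is the point of $\Sigma$ nearest to $x$. Together with (V3), this gives on every fixed ball
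\begin{equation}\label{nondeg}
|\nabla\zeta(x)|\ge c\dist(x,\Sigma).
\end{equation}

Fix $\Lambda\ge1$ which bounds the contribution of the smooth potentials to the matrix $ND^2E_N$. Then $\bA$ has at most $k$ eigenvalues below $-N\Lambda$. Set
\[
\epsilon:=c_d(N\Lambda)^{-1/d},\qquad\text{so that }\ \epsilon\le h\le C.
\]
We first discard the crowded particles and those which they push strongly.

\begin{lemma}\label{lem_G}
There is a set $G$ of indices with $\kappa:=1-|G|/N\le Ck/N$ and $r_i\ge\epsilon$ for $i\in G$, such that $g_i:=\frac1N\sum_{j\notin G}|x_i-x_j|^{1-d}$ satisfies
\begin{equation}\label{g}
g_i\le Ch\quad(i\in G),\qquad \frac1N\sum_{i\in J}g_i\le C\kappa\Big(\frac{|J|}N\Big)^{1/d}\quad(J\subset G).
\end{equation}
\end{lemma}

\begin{proof}
By Theorem \ref{thm_E}, the set $J_0=\{i:r_i<\epsilon\}$ has at most $Ck$ elements. Let $J$ be disjoint from $J_0$ and let $l\notin J$. The $m$-th closest point of $J$ to $x_l$ is at distance at least $\epsilon m^{1/d}/3$. Hence
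\begin{equation}\label{count}
\frac1N\sum_{i\in J}|x_i-x_l|^{1-d}\le C\Big(\frac{|J|}N\Big)^{1/d}.
\end{equation}
Let $J_1$ consist of the $i\notin J_0$ with $\frac1N\sum_{l\in J_0}|x_i-x_l|^{1-d}>h$. Summing \eqref{count} over $l\in J_0$ gives $h|J_1|\le Ck(|J_1|/N)^{1/d}$, so $|J_1|\le Ck$.

Let $G$ be the complement of $J_0\cup J_1$. The first bound in \eqref{g} follows from the definition of $J_1$ and from \eqref{count} with $J=J_1$. The second follows by summing \eqref{count} over $l\notin G$.
\end{proof}

We also need a Liouville theorem for the equation $\Delta\Psi=\mathrm{const}$ in $\{\nabla\Psi\ne0\}$, whose local theory was developed in \cite{CS02}.

\begin{lemma}\label{lem_L}
Let $f_*>0$, and let either $Z=0$ or $Z(y)=\frac{f_*}2(y\cdot e-b)_+^2$ with $|e|=1$. Suppose that $U\in C^1(\R^d)$ has bounded gradient, bounded Laplacian and $[U]_{\R^d}<\infty$. If $\Delta(U+Z)=f_*$ in $\{\nabla(U+Z)\ne0\}$, then $U$ is constant.
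\end{lemma}

\begin{proof}
Let $\tau$ be a unit vector with $\partial_\tau Z\equiv0$. Then $\partial_\tau U$ is harmonic where it does not vanish. Suppose $m=\sup\partial_\tau U>0$, and take a maximizing sequence $y_n$. A subsequence of $U(\cdot+y_n)-U(y_n)$ converges in $C^1_{loc}$ to some $\bar U$. The function $\partial_\tau\bar U$ is harmonic where it is positive, and it attains its maximum $m$. So $\partial_\tau\bar U\equiv m$, which contradicts $[\bar U]_{\R^d}<\infty$. Applying this to $\pm\tau$ gives $\partial_\tau U\equiv0$. This settles the case $Z=0$.

In the other case $U$ depends only on $t=y\cdot e$. The continuous function $p(t)=U'(t)+f_*(t-b)_+$ has slope $f_*$ wherever it is nonzero. It cannot take a negative value, because it is bounded as $t\to-\infty$. It is positive for large $t$, and once positive it stays positive. Hence $p=f_*(t-b')_+$ for some $b'$. Then $U'=f_*(b-b')$ for large $t$. The H\"older bound forces $b'=b$, and so $U'\equiv0$.
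\end{proof}

We now spread each particle of $G$ over the ball $D_i=B(x_i,\epsilon/2)$. These balls are disjoint, so
\[
\rho:=\frac1N\sum_{i\in G}\frac{\chi_{D_i}}{|D_i|}\qquad\text{satisfies}\qquad 0\le\rho\le C,\quad\int\rho\rd x=1-\kappa .
\]
Recall the elementary bound
\begin{equation}\label{interp}
\|\nabla\cN*\varrho\|_{L^\infty}\le C\|\varrho\|_{L^\infty}^{1-1/d}\|\varrho\|_{L^1}^{1/d}.
\end{equation}
By Newton's theorem, disjoint balls interact as point charges, and a ball exerts no net force on itself. The equilibrium equations therefore give
\begin{equation}\label{balance}
\Big|\fint_{D_i}\nabla\cN*\rho\rd x+\nabla\cV(x_i)\Big|\le Cg_i\le Ch,\qquad i\in G.
\end{equation}
In particular $|\nabla\cV(x_i)|\le C$ for $i\in G$. By (V1), $\supp\rho\cup\Sigma\subset B_{R-2}$ for a fixed $R$. Define
\[
\sigma:=\rho-(1-\kappa)\rho_\infty,\qquad u:=\cN*\sigma,\qquad M:=\|\nabla u\|_{L^\infty}\le C .
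\]
Note that $\sigma$ has zero mass and that $\nabla(\cN*\rho+\cV)=\nabla(u+\zeta)+O(\kappa)$. Also $\kappa\le Ch^d\le Ch^2$, and the mean of $\nabla\cV$ over $D_i$ is $\nabla\cV(x_i)+O(\epsilon^2)$. Hence
\begin{equation}\label{F0}
F_i:=\fint_{D_i}\nabla(u+\zeta)\rd x\qquad\text{satisfies}\qquad|F_i|\le C(g_i+h^2).
\end{equation}
A ball of radius $r\ge\epsilon$ contains at most $CNr^d$ particles of $G$. So by \eqref{g},
\begin{equation}\label{F}
|F_i|\le Ch,\qquad \frac1N\sum_{i\in G,\ x_i\in B(z,r)}|F_i|\le Ch^2r^{d-1}\quad\text{for }h\le r\le R.
\end{equation}
Finally, \eqref{nondeg} and the first bound in \eqref{F} imply
\begin{equation}\label{near}
\dist(x_i,\Sigma)\le C(M+h),\qquad i\in G.
\end{equation}

\begin{proposition}\label{prop_M}
$M\le Ch$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence of equilibria with $M/h\to\infty$. Since $M\le C$, we have $h\to0$ and $\kappa\to0$. We omit the index of the sequence, pass to subsequences freely, and assume $M\ge h$.

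\smallskip
{\bf STEP 1} --- $M\to0$. The densities $\rho$ converge weakly-$*$ in $L^\infty$ to a compactly supported probability density $\rho_*$. The fields $\nabla\cN*\rho$ are equicontinuous and decay uniformly at infinity, so they converge uniformly to $\nabla\cN*\rho_*$. Each point of $\supp\rho_*$ is a limit of particles of $G$. By \eqref{balance}, $\rho_*$ is a steady state. So $\rho_*=\rho_\infty$ by (V2), and $M\to0$.

By \eqref{near}, $\sigma$ is supported in $\Sigma':=\{\dist(\cdot,\Sigma)\le C_1M\}\subset B_{R-1}$ for a fixed $C_1$.

\smallskip
{\bf STEP 2} --- Averages of the field are quadratically small. Let $\varphi\in C^1_c(B_1)$. We claim that whenever $B(z,2r)\subset\Sigma$,
\begin{equation}\label{avg}
\Big|\int\nabla u(z+ry)\varphi(y)\rd y\Big|\le C_\varphi\min\Big\{M,\frac{M^2}r\Big\}\le C_\varphi M^{3/2}r^{-1/2}.
\end{equation}
We may assume $r\ge M$. Inside $\Sigma$ we have $-\Delta u=\rho-(1-\kappa)f$. In terms of the Maxwell stress tensor, which plays a similar role in \cite{SS03,Ser20}, this gives
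\begin{equation}\label{stress}
(1-\kappa)f\nabla u=\rho\nabla u+\nabla\cdot\big(\nabla u\otimes\nabla u-\tfrac12|\nabla u|^2\mathrm{Id}\big).
\end{equation}
Test with $\xi(x)=r^{-d}\varphi((x-z)/r)/f(x)$, for which $|\xi|\le Cr^{-d}$ and $|\nabla\xi|\le Cr^{-d-1}$. The stress contributes at most $CM^2/r$. At most $CNr^d$ balls $D_i$ meet $\supp\xi$, and they lie in $\Sigma$, where $\nabla\zeta=0$. So by \eqref{F},
\[
\Big|\int\xi\rho\nabla u\rd x\Big|\le\frac1N\sum_{i\in G}|\xi(x_i)||F_i|+\frac{C\epsilon M}r\le\frac{C(h^2+\epsilon M)}r\le\frac{CM^2}r .
\]
This proves \eqref{avg}.

\smallskip
{\bf STEP 3} --- H\"older bound on $\Sigma'$. Since $\Sigma$ is connected with $C^2$ boundary, any $x,x'\in\Sigma$ are joined by a unit speed curve $\Gamma:[0,l]\to\Sigma$ with $l\le C|x-x'|$ and $B(\Gamma(s),2r(s))\subset\Sigma$, where $r(s)=c\min\{s,l-s\}$. Fix $\varphi$ with $\int\varphi=1$. Then
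\[
u(x')-u(x)=\int_0^l\!\!\int\nabla u\big(\Gamma(s)+r(s)y\big)\cdot\big(\Gamma'(s)+r'(s)y\big)\varphi(y)\rd y\rd s .
\]
Applying \eqref{avg} to $\varphi$ and to $y\varphi$ gives $[u]_\Sigma\le CM^{3/2}$.

For two points of $\Sigma'$ at distance at most $M$ we use $|\nabla u|\le M$. For points farther apart we project onto $\Sigma$, at a cost of $CM^2$. In both cases we get
\begin{equation}\label{hol1}
[u]_{\Sigma'}\le CM^{3/2}.
\end{equation}

{\bf STEP 4} --- H\"older bound on $\R^d$. The function $u$ is harmonic outside $\Sigma'$. Since $\sigma$ has zero mass, $u$ tends to zero at infinity and has zero mean on large spheres. By the strong maximum principle it cannot have a strict sign on $\Sigma'$. Therefore
\begin{equation}\label{osc}
\|u\|_{L^\infty(\R^d)}\le\osc_{\Sigma'}u ,
\end{equation}
and the right side is at most $CM^{3/2}$.

Each $z\in\partial\Sigma'$ lies on the boundary of a ball $B(z_0,r_0)\subset\Sigma'$, with $r_0>0$ depending only on $\Sigma$. In $B_R\setminus\Sigma'$ the harmonic function $\omega(x)=\cN(z-z_0)-\cN(x-z_0)$ satisfies $0<\omega\le C|x-z|$ and $|\nabla\omega|\ge c$. So
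\[
\Delta\omega^{1/2}=-\tfrac14\omega^{-3/2}|\nabla\omega|^2\le-c|x-z|^{-3/2}.
\]
Hence, for a large fixed $K$, the function $\beta=|x-z|^{1/2}+K\omega^{1/2}$ is superharmonic in $B_R\setminus\Sigma'$. By \eqref{hol1} and \eqref{osc}, the bound $|u-u(z)|\le CM^{3/2}\beta$ holds on the boundary of this region, and hence inside it.

Together with \eqref{hol1} and \eqref{osc}, this gives $|u(x)-u(x')|\le CM^{3/2}|x-x'|^{1/2}$ whenever one of the two points lies in $\Sigma'$. For the remaining pairs, apply the maximum principle to $u(\cdot+a)-u$, $a\in\R^d$. We conclude that
\begin{equation}\label{hol2}
[u]_{\R^d}\le CM^{3/2}.
\end{equation}

{\bf STEP 5} --- Blow-up at the length $M$. By the maximum principle, $|\nabla u(z)|=M$ at some $z\in\Sigma'$. We may assume $z\to z_*\in\Sigma$, and we put $f_*=f(z_*)>0$. The functions
\[
U_M(y)=\frac{u(z+My)-u(z)}{M^2}
\]
have bounded gradients and Laplacians. By \eqref{hol2} they also have bounded $C^{1/2}$ seminorms. So they converge in $C^1_{loc}$ to a function $U$ with the same bounds and with $|\nabla U(0)|=1$.

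The sets $(\Sigma-z)/M$ converge either to $\R^d$ or to a half-space $\{y\cdot e\le b\}$. By \eqref{edge}, the functions $Z_M(y)=\zeta(z+My)/M^2$ converge in $C^1_{loc}$ to a function $Z$ as in Lemma \ref{lem_L}.

The rescaled balls $D_i$ have radius $\epsilon/(2M)\to0$, and the mean of $\nabla(U_M+Z_M)$ over each of them is $F_i/M=O(h/M)\to0$. So they eventually avoid a neighborhood of any point where $\nabla(U+Z)\ne0$. Since $\Delta(u+\zeta)=f-\rho-\kappa\rho_\infty$, we get $\Delta(U+Z)=f_*$ near such a point. By Lemma \ref{lem_L}, $U$ is constant. This contradicts $|\nabla U(0)|=1$.
\end{proof}

\begin{proof}[Proof of \eqref{main1} and \eqref{main2}]
By Proposition \ref{prop_M} and \eqref{near}, every $i\in G$ satisfies \eqref{main2}. It remains to convert the bound on the field into a matching. We follow the idea of Laczkovich \cite{Lac92} and of Sodin and Tsirelson \cite{SoT10}, with a reflection to handle $\partial\Sigma$. We may assume that $h$ is small, since otherwise \eqref{main1} is trivial.

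Let $\rho'$ be $\rho$ plus a mass $1/N$ spread uniformly over $B(\hat x_i,h)$ for each $i\notin G$. The added density is bounded and has mass $\kappa\le Ch^d$. By \eqref{interp} and Proposition \ref{prop_M},
\begin{equation}\label{field}
\|\nabla\cN*(\rho'-\rho_\infty)\|_{L^\infty}\le Ch .
\end{equation}
Each particle is now represented in $\rho'$ by a mass $1/N$ located within $C_2h$ of $\hat x_i$.

Let $\psi\ge0$ be Lipschitz on $\Sigma$, with mean $\langle\psi\rangle$. We extend it by
\[
\bar\psi(x)=\vartheta(x)\psi(2\hat x-x)+(1-\vartheta(x))\langle\psi\rangle,
\]
where $0\le\vartheta\le1$ is a fixed cutoff, equal to $1$ near $\Sigma$ and supported in a thin neighborhood of $\Sigma$. By the Poincar\'e inequality, $\|\nabla\bar\psi\|_{L^1(\R^d)}\le C\|\nabla\psi\|_{L^1(\Sigma)}$. Integrating by parts and using \eqref{field},
\begin{equation}\label{dual}
\int\bar\psi\rho'\rd x\le\int\psi\rho_\infty\rd x+Ch\|\nabla\psi\|_{L^1(\Sigma)} .
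\end{equation}

Let $\ell=Lh$, with $L\ge3C_2$ a large constant, and let $\{z_a\}$ be a maximal $\ell$-separated subset of $\Sigma$. Normalizing the functions $(2-|x-z_a|/\ell)_+$ gives a partition of unity $\{\psi_a\}$ on $\Sigma$ with
\[
\|\nabla\psi_a\|_{L^1(\Sigma)}\le C\ell^{d-1}\le\frac C\ell\int\psi_a\rho_\infty\rd x .
\]
Given a set $I$ of indices, put $Y=\{\hat x_i:i\in I\}$. Let $\psi$ be the sum of the $\psi_a$ with $\dist(z_a,Y)\le3\ell$, and let $\mathcal S=\{a:3\ell<\dist(z_a,Y)\le7\ell\}$. Then $\bar\psi=1$ on the masses representing $I$, and $\psi=1-\sum_{a\in\mathcal S}\psi_a$ on $\supp\psi$. By \eqref{dual}, for $L$ large,
\[
\frac{|I|}N\le\int\psi\rho_\infty\rd x+\frac CL\sum_{a\in\mathcal S}\int\psi_a\rho_\infty\rd x\le\rho_\infty\Big(\bigcup_{i\in I}B(\hat x_i,9\ell)\Big).
\]
This is Hall's condition. Apply the max-flow min-cut theorem to the finitely many cells cut out by these balls. It gives disjoint sets $\Omega_i\subset B(\hat x_i,9\ell)$ with $\rho_\infty(\Omega_i)=1/N$, which proves \eqref{main1}.
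\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $k=0$ no particle is discarded, so only the energy bound needs a proof. For a bounded, compactly supported probability density $\varrho$, the energy $E[\varrho]=\int(\frac12\cN*\varrho+\cV)\varrho\rd x$ satisfies
\[
E[\varrho]-E[\rho_\infty]=\int\zeta\varrho\rd x+\frac12\int|\nabla\cN*(\varrho-\rho_\infty)|^2\rd x\ge0 .
\]
Here $\zeta\ge0$ because $\zeta$ attains its minimum, necessarily on $\Sigma$ by (V3).

For $\varrho=\rho$ the right side is at most $Ch^2$. Indeed, $\zeta\le Ch^2$ on $\supp\rho$. Also $\|u\|_{L^\infty}\le CM$ by the argument for \eqref{osc}. So, with a fixed cutoff $\vartheta$ equal to $1$ on $B_R$, we have $\int|\nabla u|^2=\int u\sigma=\int\nabla(\vartheta u)\cdot\nabla u\le CM^2$.

We finish with Onsager's smearing argument, as used in \cite{RS16}. Spread the points of any configuration $X'$ over balls of radius $\epsilon/2$, obtaining a density $\varrho$. Since $\cN$ is superharmonic, $E[\varrho]\le E_N(X')+s_N+C\epsilon^2$, where the self-energy $s_N$ of the balls does not depend on $X'$. For $X$ the balls are disjoint, so $E[\rho]\ge E_N(X)+s_N-C\epsilon^2$. Hence $E_N(X)-E_N(X')\le E[\rho]-E[\rho_\infty]+C\epsilon^2\le Ch^2$.
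\end{proof}

\section{Equilibria of Newtonian repulsion with near-quadratic attraction}\label{sec_W}

Normalize $w(0)=0$. Since $w$ is radial, \eqref{W} gives
\begin{equation}\label{w}
|w(x)|\le\eta|x|^2,\qquad|\nabla w(x)|\le\eta|x|,\qquad|D^2w|\le2\eta .
\end{equation}
We take $\eta\le1/(4d)$, so that $\cW$ is uniformly convex with bounded Hessian. Center $\rho_\infty$ at the origin. It is a steady state for the radial confinement $\cW*\rho_\infty$, whose Laplacian $f$ lies in $[\frac12,\frac32]$. By Lemma \ref{lem_reg} and its proof, $\Sigma$ is a ball of volume at most $2$. We define $\zeta$ from this confinement, so that \eqref{edge} and \eqref{nondeg} hold.

\begin{proof}[Proof of Theorem \ref{thm_W}]
Lemma \ref{lem_G} is unchanged. We define $\rho,\sigma,u,M$ as before, after the translation chosen below.

\smallskip
{\bf STEP 1} --- Force balance. Estimate \eqref{balance} holds with $\cV$ replaced by $\cW*\mu_X$. This potential is uniformly convex, so the particles of $G$ form a set of bounded diameter. Translate $X$ so that $\sum_{i\in G}x_i=0$. Then these particles lie in a fixed ball $B_{R-2}$. This proves \eqref{main1} and \eqref{main2} when $h$ is not small, so we may assume $\kappa\le\frac12$.

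On $B_R$ the attraction exerted by the discarded particles equals $b_0+O(\kappa)$ for some constant vector $b_0$, because $D^2\cW$ is bounded. Sum the equilibrium equations over $G$. The internal forces cancel, and \eqref{g} gives $b_0=O(\kappa)$.

Since $\sigma$ has zero mass and zero first moment, $|x|^2*\sigma$ is constant. It follows that the bounds in \eqref{F0} and \eqref{F} hold for
\[
F_i:=\fint_{D_i}\nabla(u+v+\zeta)\rd x,\qquad v:=w*\sigma .
\]
Writing $\sigma=-\Delta u$ and integrating by parts once against a cutoff, we find $|\nabla v|+|D^2v|\le CM$ on $B_R$. So \eqref{near} holds as well.

\smallskip
{\bf STEP 2} --- The bound $M\le Ch$. We follow the proof of Proposition \ref{prop_M}. Its STEP 1 now uses the uniqueness of the centered steady state \cite[Theorem 2.4]{ST21}.

To \eqref{stress} we add the identity $(1-\kappa)f\nabla v=\rho\nabla v+\Delta u\,\nabla v$. After an integration by parts, $|\int\xi\Delta u\,\nabla v\rd x|\le CM^2/r$. So STEPS 2 and 3 of that proof apply to $u+v$, and give
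\begin{equation}\label{uv}
[u+v]_{\Sigma'}\le CM^{3/2}.
\end{equation}
Since $M\to0$, the set $\Sigma'$ lies in a ball $B'$ which depends only on $d$ and contains a neighborhood of $\Sigma$. With a cutoff $\vartheta$ equal to $1$ on $B'$, also depending only on $d$,
\[
v(x)=-\int u(y)\,\Delta_y\big(\vartheta(y)w(x-y)\big)\rd y .
\]
By \eqref{w}, $|v|\le C_d\eta\|u\|_{L^\infty}$ on $B'$. Since $w\in C^3$, also $|\nabla v|\le C\|u\|_{L^\infty}$ on $B'$. Now \eqref{osc} and \eqref{uv} give
\[
\|u\|_{L^\infty}\le CM^{3/2}+2C_d\eta\|u\|_{L^\infty}.
\]
If $\eta\le1/(4C_d)$, we conclude that $\|u\|_{L^\infty}\le CM^{3/2}$, and so $|\nabla v|\le CM^{3/2}$ on $B'$. Thus \eqref{hol1} holds, and $\nabla v/M$ vanishes in the blow-up. STEPS 4 and 5 apply as written, and $M\le Ch$.

\smallskip
{\bf STEP 3} --- Conclusion. The derivation of \eqref{main1} and \eqref{main2} from $M\le Ch$ is unchanged. The proof of Theorem \ref{thm_dyn} also applies, since the flow preserves the center of mass, and the sublevel sets of $E_N$ with a given center of mass are compact.
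\end{proof}

\section{Appendix}

\subsection{Equilibria of large index need not be close to the steady state}
Let $\cW=0$ and let $\cV$ be radial as in Lemma \ref{lem_reg}. Minimize $E_N$ among the configurations on a line through the origin. All forces are parallel to the line, so the minimizer is an equilibrium in $\R^d$. The left side of \eqref{main1} is then bounded below. By Theorem \ref{thm_V}, the index is at least $cN$ for large $N$.

For $d\ge3$ these equilibria need not even stay bounded. Take $\cV=|x|^2/2$, order the points along the line, and let $L=\max_i|x_i|$. For $m\le N/2$ we have $\sum_i|x_{i+m}-x_i|\le2Lm$, so $\sum_i|x_{i+m}-x_i|^{-1}\ge N^2/(8Lm)$. Multiplying the equilibrium equations by $x_i$ and summing, we get
\[
L^2\ge\frac1N\sum_i|x_i|^2=\frac{d-2}{2N^2}\sum_{i\ne j}\cN(x_i-x_j)\ge cL^{2-d}\log N .
\]
Thus $L^d\ge c\log N$, while $h\le C$. So $\hat x_i$ cannot be replaced by $x_i$ in \eqref{main1}.

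\subsection{Planar equilibria have no outliers}
We prove the last assertion of Theorem \ref{thm_V}. Let $d=2$ and $\Sigma=\overline B_{R_\infty}$. By \eqref{main1}, it suffices to show that every particle lies within $Ch$ of $\Sigma$. We adapt the moment recursion familiar from the semicircle law.

For $r\ge R_\infty$ we have $\zeta'(r)=\frac1r\int_{R_\infty}^rf(s)s\rd s\ge\frac a2(r-R_\infty)$. By Proposition \ref{prop_M} and \eqref{near}, there is a constant $K$ such that the disc $D=\overline B_{R_\infty+Kh}$ contains $\supp\rho$ and
\[
\frac x{|x|}\cdot\nabla(\cN*\rho+\cV)(x)\ge\frac a2\dist(x,D),\qquad x\notin D .
\]
For $i\notin G$ let $y_i$ be $x_i$ minus its projection onto $D$. Put $t_i=|y_i|$ and $m_p=\frac1N\sum_{i\notin G}t_i^p$, with $m_0=\kappa$. Since $|y_i-y_j|\le|x_i-x_j|$, for integers $p\ge1$ we have
\[
|t_i^{p-1}y_i-t_j^{p-1}y_j|\le|x_i-x_j|\sum_{q=0}^{p-1}t_i^qt_j^{p-1-q}.
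\]
If $t_i>0$, then by Newton's theorem the equilibrium equation reads
\[
\nabla(\cN*\rho+\cV)(x_i)=\frac1{2\pi N}\sum_{j\notin G,\,j\ne i}\frac{x_i-x_j}{|x_i-x_j|^2}.
\]
Multiply by $t_i^{p-1}y_i/N$, sum over $i\notin G$ and symmetrize. This gives
\[
m_{p+1}\le\frac1{2\pi a}\sum_{q=0}^{p-1}m_qm_{p-1-q},\qquad p\ge1 .
\]
In particular $m_1\le(m_0m_2)^{1/2}\le C\kappa^{3/2}$. Since $\sum_{q=0}^{p-1}(q+1)^{-2}(p-q)^{-2}\le C(p+2)^{-2}$, induction yields
\[
m_p\le\kappa\,(C_3\sqrt\kappa)^p(p+1)^{-2}
\]
for a large fixed $C_3$. Letting $p\to\infty$ in $t_i^p\le Nm_p$, we obtain $t_i\le C_3\sqrt\kappa\le Ch$. \qed

\end{document}
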